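# Hölder continuity of the Marmi–Moussa–Yoccoz function, and non-computable Julia sets with linear-time parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sum of the Brjuno function and the logarithm of the conformal radius of the quadratic Siegel disk is Hölder continuous on the whole real line. This settles a conjecture of Braverman and Yampolsky. We deduce that, in every interval of rotation numbers, every right-computable radius below the supremum is realized by a rotation number computable in linear time. We also obtain an arithmetic criterion for computability of the Julia set.

## 1. Introduction

Let $P_\theta(z)=e^{2\pi i\theta}z+z^2$. Let $r(\theta)$ be the conformal radius of its Siegel disk at $0$, with $r(\theta)=0$ if there is none. For irrational $\theta$ with convergents $p_k/q_k$, put $\beta_{-1}=1$, $\beta_k=|q_k\theta-p_k|$, and
$$\Phi(\theta)=\sum_{k\ge0}\beta_{k-1}\log\frac{\beta_{k-1}}{\beta_k}.$$
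This is Yoccoz's Brjuno function. Set $\Phi=\infty$ on $\mathbb Q$. By the theorems of Brjuno and Yoccoz [Y], $r(\theta)>0$ exactly when $\Phi(\theta)<\infty$. For such $\theta$, put
$$\Upsilon(\theta)=\Phi(\theta)+\log r(\theta).$$
A real number is *right-computable* if it is the limit of a computable non-increasing sequence of rationals. Computability of compact sets refers to the Hausdorff metric.

### Previous results

* Braverman and Yampolsky [BY1] proved that $R\in[0,0.1]$ is the radius for some computable parameter if and only if $R$ is right-computable. Hence some computable parameters have non-computable Julia sets. In [BY2] the range is extended to $R<\sup r$.
* They showed that the parameter can be computed in polynomial time, *assuming* their conjecture that $\Upsilon$ has a computable modulus of continuity [BY1, §6]. They also observed that this conjecture makes $\Upsilon$ computable; see [BY2, RY].
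* Buff and Chéritat [BC2] proved that $\Upsilon$ extends continuously to $\mathbb R$, without a modulus of continuity.
* Marmi, Moussa and Yoccoz [MMY] conjectured that $\Upsilon$ is $1/2$-Hölder. Cheraghi and Chéritat [CC] proved this for the restriction of $\Upsilon$ to numbers of sufficiently high type, a nowhere dense null set.

To my knowledge, no quantitative modulus of continuity was known on any interval.

### New results

**Theorem A.** There is a constant $C$ such that, for all real $a,b$ with $0<|a-b|\le1/4$,
$$|\Upsilon(a)-\Upsilon(b)|\le C|a-b|^{1/16}\log\frac1{|a-b|}.$$
In particular, the Braverman–Yampolsky conjecture holds. Moreover, for almost every $\theta$ and every $\kappa\in(0,1/4)$, we have $|\Upsilon(y)-\Upsilon(\theta)|\le C_{\theta,\kappa}|y-\theta|^\kappa$ for all real $y$.

Call $\theta$ *linear-time* if a multitape Turing machine prints its binary expansion, producing the first $n$ digits in $O(n)$ steps.

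**Theorem B.** Let $I\subset(0,1)$ be a nonempty open interval, and let $0\le R<\sup_I r$. The following are equivalent:

1. $R$ is right-computable.
2. $R=r(\theta)$ for a computable $\theta\in I$.
3. $R=r(\theta)$ for a linear-time irrational $\theta\in I$.

Consequently, linear-time $\theta$ with non-computable Julia set $J(P_\theta)$ are dense.

**Theorem C.** The function $\Upsilon$ is computable. The set $J(P_\theta)$ is computable with an oracle for $\theta$ if and only if $\Phi(\theta)$ is infinite or is computable with an oracle for $\theta$. In particular, if $J(P_\theta)$ is not computable with such an oracle, then $\theta$ is a Liouville number and $e^{2\pi i\theta}$ is transcendental.

Theorem B strengthens both the main theorem and the conditional theorem of [BY1]. By Theorem C, such non-computable examples cannot have algebraic multipliers. We do not reach the exponent $1/2$ conjectured in [MMY].

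### Method

We compare the values of $\Upsilon$ at neighbouring rationals, using Chéritat's parabolic explosion function as a coordinate. This coordinate and the model vector field in §5 come from the work of Chéritat and of Buff–Chéritat [BC2, BC3].

The main new ingredient is Lemma 2, which shows that the coordinate is univalent on an explicit disk for *every* rational. In §7 we adapt the padding idea of [BY1] to lacunary binary expansions.

## 2. Preliminaries

The positive constants $C,c$ and those in $O(\cdot)$ are absolute, except in running times. Fractions are reduced.

### Continued fractions

For a finite or infinite expansion $t=[a_0;a_1,\dots]$, define $\beta_k$ as above, with $(p_{-1},q_{-1})=(1,0)$. Whenever the terms are defined,
$$q_{k+1}\beta_k+q_k\beta_{k+1}=1,\qquad \frac1{2q_{k+1}}\le\beta_k\le\frac1{q_{k+1}},\qquad q_{k+2}\ge2q_k.$$
Put
$$S_n(t)=\sum_{k=0}^{n-1}\beta_{k-1}\log\frac{\beta_{k-1}}{\beta_k}.$$
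For $x=p/q=[a_0;\dots,a_n]$, put $T(x)=S_n(x)$. Both expansions of $x$ give the same value. Since $\beta_{n-1}=1/q$, we have $0\le T(x)\le\log q$.

Call $x=p/q$ and $x'=p'/q'$ *neighbours* if $|x-x'|=1/(qq')$ and $q<q'$. We can then write
$$x=[a_0;\dots,a_n],\qquad x'=[a_0;\dots,a_n,a].$$
Every irrational between them has $x$ as its $n$-th convergent and satisfies $q_{n+1}\ge q'$.

**Lemma 1.**

(a) If $x=p_n/q_n$ is a convergent of $t$, then $|S_n(t)-T(x)|\le Cq_n|t-x|$.

(b) For neighbours,
$$T(x')-T(x)=\frac1q\log\frac{q'}q+O\Big(\frac{\log q'}{q'}\Big).$$

*Proof.* (a) Between $x$ and $t$, each $\beta_k$ with $k<n$ is affine with slope $\pm q_k$. Using $1+\log y\le y$, the derivative of the $k$-th summand has modulus at most
$$q_{k-1}\Big(1+\log\frac{\beta_{k-1}}{\beta_k}\Big)+q_k\frac{\beta_{k-1}}{\beta_k}\le\frac2{\beta_k}\le4q_{k+1}.$$
These bounds sum to $O(q_n)$.

(b) At $x'$ we have $\beta_n=1/q'$ and $\beta_{n-1}=a/q'$. By (a),
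$$T(x')=T(x)+\frac{a\log a}{q'}+O(1/q').$$
Now use $a\le q'/q\le a+1$. ∎

### Results used

Besides classical function theory, including Koebe's theorems, we use the following.

**(F1)** [BC2, Theorem 1 and §2]. The function $\Upsilon$ extends to a continuous $1$-periodic function on $\mathbb R$. For $x=p/q$, one has $P_x^q(z)=z+Az^{q+1}+\cdots$ with $A\ne0$, and
$$\Upsilon(x)=T(x)+\frac1q\log\frac{2\pi}{q|A|}.$$

**(F2)** [BC1; BC2, Proposition 1]. Let $x=p/q$ and $\zeta=e^{2\pi ix}$. There is a holomorphic function $\chi$ on $\{|\delta|^q<q^{-3}\}$, vanishing exactly at $0$, with $\chi(\zeta\delta)=P_{x+\delta^q}(\chi(\delta))$.

**(F3)** (Goluzin's inequality; see [D, Chapter 4].) Write $H[z,w]=(H(z)-H(w))/(z-w)$, with $H[z,z]=H'(z)$. If $H(z)=z+\cdots$ is univalent on the unit disk $\mathbb D$ and $|z|,|w|\le t<1$, then
$$|H[z,w]|\ge(1-t^2)\Big|\frac{H(z)H(w)}{zw}\Big|\ge\frac{1-t^2}{16}.$$

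**(F4)** [BBY]; see also [BY1, §2]. With an oracle for $\theta$, the set $J(P_\theta)$ is computable if and only if $r(\theta)$ is.

### Normalization

We replace $P_\alpha$ by its linear conjugate
$$Q_\alpha(z)=e^{2\pi i\alpha}(z+z^2).$$
Accordingly, we multiply the function in (F2) by $e^{-2\pi i(x+\delta^q)}$ and call the result $\chi=\chi_x$. The value of $|A|$ is unchanged. For every $\varepsilon$ we now have the exact identity
$$Q_{x+\varepsilon}(\chi(\delta))=e^{2\pi i(\varepsilon-\delta^q)}\chi(\zeta\delta).\tag{1}$$

Each $\chi(\delta)$ is periodic under $Q_{x+\delta^q}$, so $|\chi|\le B:=1+e^{2\pi}$. The domain of $\chi$ has radius at least $1/3$, so $|\chi(\delta)|\le3B|\delta|$.

Dividing $Q^q_{x+\delta^q}(\chi(\delta))=\chi(\delta)$ by $\chi(\delta)$ and comparing coefficients of $\delta^q$ gives $A\chi'(0)^q=-2\pi iq$. Put $L(x)=|\chi_x'(0)|$. Then (F1) reads
$$\Upsilon(x)=T(x)+\log L(x)-\frac{2\log q}q.\tag{2}$$
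Since $\Upsilon$ is bounded,
$$c/q\le L(x)\le C.\tag{3}$$

## 3. Univalence of the explosion function

**Lemma 2.** There is $c_0\in(0,1)$ such that, for every $x=p/q$, the function $\chi_x$ is univalent on the disk about $0$ of radius
$$\rho_x=(c_0q^{-7})^{1/q}.$$

*Proof.* The idea is that a failure of injectivity propagates around the circle by (1), contradicting the mean value property.

Let $\rho>0$ be the radius of univalence of $\chi$, and put $\eta=\rho^q$. Suppose $\eta<c_0q^{-7}$, where $c_0\le1/10$. The constants below do not depend on $c_0$.

Put $b=\rho\chi'(0)$ and $H(z)=\chi(\rho z)/b$. Then $H(z)=z+\cdots$ is univalent on $\mathbb D$. It is holomorphic on $|z|<\Lambda$, where $\Lambda^q=1/(q^3\eta)>10$. By (3), $|H(z)|\le Cq|z|$ on this larger disk. Cauchy's estimate from $|z|\le e^{1/q}$ gives $|H'|\le Cq^2$ on $\overline{\mathbb D}$.

By (1) with $\varepsilon=0$,
$$\zeta^{-1}H(\zeta z)=H(z)+bH(z)^2+E(z),\qquad E(z)=(1-e^{-2\pi i\eta z^q})\zeta^{-1}H(\zeta z).$$
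We have $|E|\le Cq\eta$ on $|z|\le e^{1/q}$, so $|E'|\le Cq^2\eta$ on $\overline{\mathbb D}$.

There are $z_1,z_2\in\overline{\mathbb D}$ with $H[z_1,z_2]=0$. Otherwise, by compactness, $H$ would be univalent on a larger disk. For $|t|<\Lambda$, define
$$D(t)=H[tz_1,tz_2],\qquad m(t)=1+bH(tz_1)+bH(tz_2).$$
Then $D(0)=1$, $D(1)=0$ and $|m|\le1+2B$. Taking divided differences in the functional equation gives
$$D(\zeta t)=m(t)D(t)+O(q^2\eta)\qquad(|t|\le1).\tag{4}$$

We next bound the products $M_k(t)=\prod_{j=0}^{k-1}m(\zeta^jt)$ for $0\le k\le q$. On the circle $|t|=e^{-1/q^2}$, (F3) and the bound on $H'$ give $cq^{-2}\le|D(t)|\le Cq^2$. On that circle, (4) therefore gives
$$|m(t)|\le(1+Cq^4\eta)\frac{|D(\zeta t)|}{|D(t)|}.$$
The product telescopes, and $q^5\eta\le1$, so $|M_k|\le Cq^4$ there.

On $|t|=e^{1/q}$ we have $|M_k|\le(1+2B)^q$. Apply Hadamard's three circles theorem at $|t|=1$. The outer circle has weight $1/(q+1)$, so
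$$|M_k(t)|\le Cq^4\qquad(|t|=1).$$
Iterating (4) from $D(1)=0$ now yields
$$|D(\zeta^j)|\le q\cdot Cq^4\cdot q^2\eta=Cq^7\eta\qquad(0\le j<q).$$

On the other hand, write $D(t)=\sum d_kt^k$. Cauchy's estimates for $H$ give $|d_k|\le Cq(k+1)\Lambda^{-k}$. Hence
$$\frac1q\sum_{j=0}^{q-1}D(\zeta^j)=1+\sum_{n\ge1}d_{nq}=1+O(q^5\eta).$$
Thus $1\le Cq^7\eta<Cc_0$, which is false for small $c_0$. ∎

## 4. Orbits in the explosion coordinate

**Lemma 3.** Let $f$ be univalent on $|z|<\rho$ with $f(0)=0$, and put $g(z)=f(z)/(zf'(z))$. Let $0<d\le1$ and $|z|\le e^{-d}\rho$.

(a) We have $|g(z)|\le C/d$. For $|v|\le d/2$,
$$g(e^vz)=g(z)+O(|v|/d^2),\qquad f(e^vz)-f(z)=vzf'(z)\big(1+O(|v|/d)\big).$$

(b) If $|t|\le cd^2$, then $e^tf(z)=f(e^vz)$ for some $v=tg(z)+O(|t|^2/d^3)$.

*Proof.* Koebe's estimate $|g(z)|\le(\rho+|z|)/(\rho-|z|)$ and Cauchy's estimate give the assertions about $g$.

For the rest we may assume $z\ne0$. The map $v\mapsto f(e^vz)/f(z)-1$ is univalent on $|v|<d$, with derivative $1/g(z)$ at $0$. The distortion theorem gives the remaining assertion of (a).

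The image of this map contains the disk about $0$ of radius $d/(4|g(z)|)$, which is at least a constant times $d^2$. By the distortion theorem, the inverse is $y\mapsto g(z)y(1+O(|y|/d^2))$ on the disk of half that radius. Take $y=e^t-1$. ∎

Fix $x=p/q$, a radius $\rho\le\rho_x$, and $0<d\le1$. Let $g=\chi/(\delta\chi')$. By (1) and Lemma 3,
$$Q_{x+\varepsilon}^j(\chi(\delta))=\chi(\delta_j),\qquad\delta_j=e^{V_j}\zeta^j\delta,$$
where $V_0=0$ and, with $t_j=2\pi i(\varepsilon-\delta_j^q)$,
$$V_{j+1}-V_j=t_jg(\zeta\delta_j)+O(|t_j|^2/d^3)=O(|t_j|/d).\tag{5}$$
This recursion is valid as long as $|\delta_j|\le e^{-d}\rho$ and $|t_j|\le cd^2$.

The average $q^{-1}\sum_{j=1}^qg(\zeta^j\delta)$ is a holomorphic function of $w=\delta^q$. It equals $1$ at $0$. By Lemma 3 with $d=1/q$, it is $O(q)$ on $|w|\le\rho_x^q/e$. Schwarz's lemma gives
$$\frac1q\sum_{j=1}^qg(\zeta^j\delta)=1+O(q^8|\delta|^q)\qquad(|\delta|^q\le\rho_x^q/e).\tag{6}$$

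The next lemma turns bounded orbits into lower bounds for $L$.

**Lemma 4.** Let $x=p/q$, and let $\psi:\mathbb D\to\mathbb C$ be holomorphic with $\psi(0)=0$. If $|Q_x^n\circ\psi|\le B$ for some $n\ge q$, then
$$\log L(x)\ge\log|\psi'(0)|-C/q.$$

*Proof.* The region $|z|>B$ is forward invariant, so $\psi$ and $Q_x^q\circ\psi$ are bounded by $B$. Cauchy's estimate for the coefficient of $z^{q+1}$ in their difference gives $|A||\psi'(0)|^{q+1}\le2B$. Since $|A|=2\pi q/L(x)^q$, (3) gives
$$|\psi'(0)|^{q+1}\le CL(x)^q/q\le CL(x)^{q+1}.\qquad∎$$

## 5. Comparing neighbours

Throughout this section, $x=p/q$ and $x'=p'/q'$ are neighbours. We write
$$\varepsilon=x'-x,\qquad L=L(x),\qquad L'=L(x'),\qquad\chi=\chi_x.$$
Put $m=\lceil q'/q\rceil$. Then $mq\ge q'$ and $m\le2/(q^2|\varepsilon|)$.

**Proposition 5.** For all neighbours,
$$|\log L'-\log L|\le C\Big(|\varepsilon|^{1/4}+\frac{\log q'}q\Big).$$

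*Proof.* Put $d=K|\varepsilon|^{1/4}$, with $K$ a large absolute constant. If $d>1$, then $q'$ is bounded and (3) suffices. So assume $d\le1$. Note that $q|\varepsilon|\le|\varepsilon|^{1/2}=d^2/K^2$.

Apply (5) with $\rho=|\varepsilon|^{2/q}\rho_x$. On this disk, $t_j=2\pi i\varepsilon+O(\varepsilon^2)$. If $|\delta|\le e^{-2d}\rho$ and $K$ is large, induction shows that (5) is valid for $q$ steps, with
$$|V_j|\le Cq|\varepsilon|/d\le d/2.$$
Lemma 3(a) then gives
$$V_{j+1}-V_j=2\pi i\varepsilon\,g(\zeta^{j+1}\delta)+O(q\varepsilon^2/d^3).$$
Sum over $j$ and use (6), noting that $q^8|\delta|^q\le q\varepsilon^2$. This gives
$$V_q=2\pi iq\varepsilon+O(q^2\varepsilon^2/d^3).$$

The main term is imaginary. Thus up to $m$ successive blocks of $q$ iterates change $\log|\delta|$ by at most $C|\varepsilon|/d^3=Cd/K^4\le d$. If initially $|\delta|<e^{-3d}\rho$, every block therefore starts in $|\delta|\le e^{-2d}\rho$, as required.

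Lemma 4, applied to $x'$ and $\psi(z)=\chi(e^{-3d}\rho z)$, gives
$$\log L'\ge\log L+\log\rho-3d-C/q'.$$

For the reverse inequality, use the coordinate $\chi_{x'}$, the perturbation $-\varepsilon$, and the radius $\tilde\rho=|\varepsilon|^{2/q'}\rho_{x'}$. As above, (5) gives $|V_j|\le d/2$ for $j\le q$ when $|\delta|\le e^{-2d}\tilde\rho$. These $q$ steps suffice to apply Lemma 4 to $x$, so
$$\log L\ge\log L'+\log\tilde\rho-2d-C/q.$$
Both $\log\rho$ and $\log\tilde\rho$ are $O((\log q')/q)$. ∎

When $q'$ is much larger than $q$, we need a finer estimate.

**Proposition 6.** There is $c_1>0$ such that, if $q^8\le c_1q'$, then
$$\Big|\log L'-\log L-\frac1q\log|\varepsilon|\Big|\le C\frac{q^3}{\sqrt{q'}}.$$

*Proof.* Put
$$\sigma=K(q^9|\varepsilon|)^{1/2},\qquad\mu=\frac{|\varepsilon|}\sigma,\qquad s=q^8\mu=\frac{\sigma}{K^2q}.$$
We first choose $K$ large, and then choose $c_1$ so small that $\sigma\le1/100$. The constants in Steps 1–4 are independent of these choices. Note that $s\le K^{-2}$ and $\sigma/q=Kq^3/\sqrt{q'}$.

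Let $\Omega=\{|\delta|^q<3\mu\}$. For large $K$, this disk lies in $\{|\delta|\le e^{-2/q}\rho_x\}$. Write
$$w=\delta^q,\qquad\xi(\delta)=\frac w{\varepsilon-w},\qquad\text{so that}\qquad w=\frac{\varepsilon\xi}{1+\xi}.$$
The function $\xi$ linearizes the vector field $2\pi iq\delta(\varepsilon-\delta^q)\,\partial_\delta$. We will use the implication
$$|1+\xi(\delta)|\ge\sigma/2\quad\Longrightarrow\quad|\delta|^q\le\tfrac52\mu.\tag{7}$$

**Step 1: the $q$-th iterate.** We claim that, for $\delta\in\Omega$,
$$Q_{x'}^q(\chi(\delta))=\chi(e^V\delta),\qquad V=2\pi iq(\varepsilon-w)(1+O(s)).\tag{8}$$

Use (5) with $\rho=\rho_x$ and $d=1/q$. Here $t_0=O(\mu)$. Suppose $j\le q$ and $|t_k|\le2|t_0|$ for all $k<j$. Then $|V_j|\le Cq^2|t_0|\le1/(2q)$, and
$$t_j-t_0=-2\pi iw(e^{qV_j}-1)=O(q^3\mu|t_0|).$$
So $|t_j|\le2|t_0|$, and the induction continues for $q$ steps. By Lemma 3(a),
$$V_{j+1}-V_j=t_0\big(g(\zeta^{j+1}\delta)+O(q^4\mu)\big).$$
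Summing and using (6) proves (8).

**Step 2: the lower bound.** Suppose $0<|\xi(\delta)|\le e^{-\sigma}$. Then $\delta\in\Omega$ by (7), and (8) gives
$$\frac{\xi(\delta)}{\xi(e^V\delta)}=1+\frac{\varepsilon}{\varepsilon-w}(e^{-qV}-1)=1-2\pi iq^2\varepsilon(1+O(s)).$$
Since $\varepsilon$ is real and $q^2|\varepsilon|\le s$, this number has modulus $1+O(q^2|\varepsilon|s)$.

Thus up to $m$ blocks of $q$ iterates change $\log|\xi|$ by at most $Cs\le\sigma$. If initially $|\xi|<e^{-2\sigma}$, we can therefore apply (8) $m$ times.

Let $a=(e^{-2\sigma}|\varepsilon|)^{1/q}$, and define on $\mathbb D$
$$\psi(z)=\chi\Big(az\big(1+(az)^q/\varepsilon\big)^{-1/q}\Big).$$
The point at which $\chi$ is evaluated has $\xi=(az)^q/\varepsilon$. Hence $|Q_{x'}^{mq}\circ\psi|\le B$, and Lemma 4 gives
$$\log L'\ge\log L+\frac1q\log|\varepsilon|-\frac{2\sigma}q-\frac C{q'}.$$

**Step 3: a differential equation for the change of coordinates.** From now on put $d=\sigma/q$, so that $d\ge K/q'$. Choose $b$ with $(b\chi_{x'}'(0)/\chi'(0))^q=\varepsilon$. The function $f(z)=\chi_{x'}(bz)$ is univalent on $|z|<\Lambda$, where
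$$\Lambda=\frac{\rho_{x'}L'}{|\varepsilon|^{1/q}L}.$$
Since $\log\rho_{x'}=O((\log q')/q')$, the required upper bound follows from $\Lambda\le e^{3d}$. Suppose instead that $\Lambda>e^{3d}$.

Apply (5) at the rational $x'$, with radius $\rho_{x'}$, zero perturbation, and $1/q'$ in place of $d$. Each $t_j$ is $O(q'^{-7})$, so each increment is $O(q'^{-6})$. Since $e^{2\pi iqx'}=e^{2\pi iq\varepsilon}$, we obtain, for $|z|<e^{-d}\Lambda$,
$$Q_{x'}^q(f(z))=f(e^vz),\qquad v=2\pi iq\varepsilon+O(q'^{-5})=2\pi iq\varepsilon(1+O(s)).\tag{9}$$

Consider the open set
$$U=\{z:|z|<e^{-d}\Lambda,\ f(z)\in\chi(\Omega)\},$$
which contains $0$, and the univalent map $h=(\chi|_\Omega)^{-1}\circ f$ on $U$.

Let $z\in U\setminus\{0\}$ and $\delta=h(z)$. By (8) and (9),
$$f(e^vz)-f(z)=\chi(e^V\delta)-\chi(\delta).$$
Both $|v|/d$ and $q|V|$ are $O(s)$. Applying Lemma 3(a) to each side therefore gives $vzf'(z)=V\delta\chi'(\delta)(1+O(s))$, that is,
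$$\frac{zh'(z)}{h(z)}=\frac{\varepsilon-h(z)^q}{\varepsilon}(1+O(s)).$$
In particular $h^q\ne\varepsilon$, because $h'\ne0$.

So $\Xi=\xi\circ h$ is holomorphic on $U$ and vanishes only at $0$. By the choice of $b$, $\Xi(z)/z^q\to1$ as $z\to0$. For large $K$, the last display gives
$$\Big|\frac{z\Xi'(z)}{\Xi(z)}-q\Big|\le Cqs\le\frac\sigma{10}\qquad(z\in U).\tag{10}$$

**Step 4: a winding number contradiction.** By (7) and compactness, $U$ has the following property:

($*$) If $z_n\in U$, $z_n\to z$, $|z|\le e^{2d}$ and $|1+\Xi(z_n)|\ge\sigma/2$, then $z\in U$.

Suppose $U$ contains a disk $|z|<t$ with $t\le1/2$. The function estimated in (10) vanishes at $0$. Schwarz's lemma and radial integration give $|\log(\Xi(z)/z^q)|\le\sigma/10$ on this disk. Hence $|\Xi|\le0.6$ there, and ($*$) puts the closed disk in $U$. Since $U$ is open, it follows that $U$ contains $\{|z|\le1/2\}$, with the same estimate.

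Now follow the real segment from $1/2$ to $e^{2d}$, and then go once around the circle $\gamma=\{|z|=e^{2d}\}$. The integral of $|dz/z|$ along this path is less than $8$. As long as the path stays in $U$, integrating (10) gives
$$\Xi(z)=z^qe^u\quad\text{with }|u|\le\sigma.$$
On the segment this implies $\operatorname{Re}\Xi>0$. On $\gamma$ it implies $|\Xi|\ge e^\sigma$. In both cases $|1+\Xi|\ge\sigma$, so by ($*$) the path never leaves $U$.

Thus $\gamma\subset U$ and $|\Xi|>1$ on $\gamma$. This inequality means $\operatorname{Re}(h^q/\varepsilon)>1/2$. Hence $h(\gamma)$ has winding number zero about $0$.

The function $\chi(\delta)/\delta$ has no zero in the disk $\Omega$, so $f(\gamma)=\chi(h(\gamma))$ also has winding number zero. But $f$ is univalent and $f(0)=0$, so this winding number is one. The contradiction proves $\Lambda\le e^{3d}$. ∎

## 6. Proofs of Theorems A and C

*Proof of Theorem A.* For neighbours, (2) and Lemma 1(b) give
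$$\Upsilon(x')-\Upsilon(x)=\log L'-\log L-\frac1q\log|\varepsilon|+O\Big(\frac{\log q'}{q'}\Big).$$
If $q^8\le c_1q'$, Proposition 6 bounds this by $Cq^3/\sqrt{q'}$. Otherwise, Proposition 5 bounds it by $C((qq')^{-1/4}+(\log q')/q)$. In either case,
$$|\Upsilon(x')-\Upsilon(x)|\le C\min\big(q^{-1/2},\ q'^{-1/8}\log q'\big).\tag{11}$$

Let $\theta$ be an irrational between $x$ and $x'$. Then $x=p_n/q_n$ is a convergent of $\theta$, and $q_{n+1}\ge q'$. Sum (11) over consecutive convergents from $x$ onwards, using $q_{k+2}\ge2q_k$ and the continuity of $\Upsilon$. We obtain the same bound for $|\Upsilon(\theta)-\Upsilon(x)|$, with a larger constant. Therefore
$$\operatorname*{osc}_{[x,x']}\Upsilon\le C\min\big(q^{-1/2},\ q'^{-1/8}\log q'\big),\tag{12}$$
where $[x,x']$ is the closed interval between the neighbours.

Given $a,b$, put $N=\lfloor|a-b|^{-1/2}\rfloor\ge2$. The fractions with denominator at most $N$ divide $\mathbb R$ into intervals whose endpoints are neighbours with $N/2<q'\le N$. Each has length greater than $N^{-2}\ge|a-b|$. So $a$ and $b$ lie in the same interval or in adjacent ones, and (12) gives
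$$|\Upsilon(a)-\Upsilon(b)|\le CN^{-1/8}\log N.$$
This is the first assertion.

For the second, almost every $\theta$ satisfies $\log q_{n+1}/\log q_n\to1$. Given $y\ne\theta$ close to $\theta$, take the largest $n$ with $|y-\theta|\le1/(2q_{n+2}^2)$. Then $y$ lies between the $n$-th and $(n+1)$-st convergents of $\theta$. By (12), $|\Upsilon(y)-\Upsilon(\theta)|\le Cq_n^{-1/2}$. By maximality,
$$|y-\theta|>\frac1{2q_{n+3}^2}=q_n^{-2-o(1)}.$$
This proves the estimate near $\theta$. Boundedness of $\Upsilon$ handles the remaining $y$. ∎

*Proof of Theorem C.* By (F1), $\Upsilon(x)$ is computable from the rational $x$. By Theorem A, there is an integer $n_0$ such that $|\theta-x|\le2^{-17n-n_0}$ implies $|\Upsilon(\theta)-\Upsilon(x)|\le2^{-n}$. Hence $\Upsilon$ is computable.

If $\Phi(\theta)=\infty$, then $r(\theta)=0$ is computable. Otherwise $r(\theta)=e^{\Upsilon(\theta)-\Phi(\theta)}$. The criterion now follows from (F4).

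If $\theta$ is irrational and not Liouville, then $q_{k+1}\le Mq_k^M$ for some integer $M$ and all $k$. The $k$-th term of $\Phi(\theta)$ is at most $\log(2Mq_k^M)/q_k$. The series thus converges at a computable rate, so $\Phi(\theta)$ is computable from $\theta$.

Finally, suppose that $\theta$ is irrational and $e^{2\pi i\theta}$ is algebraic. Baker's bound for linear forms in logarithms [Ba, Theorem 3.1] gives $|q\theta-p|\ge q^{-M}$ for some $M$, all $p$, and all $q\ge2$. So $\theta$ is not Liouville. ∎

## 7. Linear-time parameters

For rational $x$, put
$$\ell(x)=\frac{\Upsilon(x)-T(x)}{\log2}.$$
This number is computable from $x$. By Lemma 1(a) and (F1), along the convergents $x$ of any irrational $\theta$,
$$\ell(x)\longrightarrow\log_2r(\theta)\in[-\infty,\infty).\tag{13}$$

**Lemma 7.** Let $x_0,x_1,\dots$ be rationals with denominators $N_j$. Suppose that
$$N_0\ge16,\qquad N_{j+1}\ge N_j^3,\qquad\frac1{N_{j+1}}\le x_{j+1}-x_j\le\frac3{N_{j+1}}.$$
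Then $\theta=\lim x_j$ is irrational, each $x_j$ is a convergent of $\theta$, and
$$\ell(x_{j+1})=\ell(x_j)-\frac{\log_2N_{j+1}}{N_j}+O(N_j^{-1/6}).$$

*Proof.* We have $1/N_{j+1}\le\theta-x_j\le4/N_{j+1}<1/(2N_j^2)$. So $\theta$ is irrational, and each $x_j$ is a convergent by Legendre's criterion.

Let $m<m'$ be the indices of $x_j$ and $x_{j+1}$ as convergents. By Lemma 1(a),
$$T(x_{j+1})-T(x_j)=\sum_{k=m}^{m'-1}\beta_{k-1}\log\frac{\beta_{k-1}}{\beta_k}+O(1/N_j),$$
where the $\beta_k$ belong to $\theta$. They satisfy
$$\frac{N_j}{N_{j+1}}\le\beta_m\le\frac{4N_j}{N_{j+1}},\qquad\beta_{m-1}=\frac1{N_j}+O(\beta_m).$$
In particular, $\beta_m\log N_{j+1}=O(1/N_j)$. The term with $k=m$ is therefore
$$\frac{\log N_{j+1}}{N_j}+O\Big(\frac{\log N_j}{N_j}\Big).$$
The other terms are nonnegative, and their sum is at most
$$\beta_m\log\frac{\beta_m}{\beta_{m'-1}}\le\beta_m\log(2N_{j+1})=O(1/N_j).$$
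Finally, $\Upsilon$ is $1/18$-Hölder by Theorem A, so $\Upsilon(x_{j+1})-\Upsilon(x_j)=O(N_j^{-1/6})$. ∎

*Proof of Theorem B.* Clearly 3 implies 2.

Suppose $\theta$ is computable. If $r(\theta)=0$, it is right-computable. Otherwise it is the decreasing limit of the uniformly computable numbers $e^{\Upsilon(\theta)-S_n(\theta)}$. So 2 implies 1.

Now assume 1. Fix a computable sequence of positive rationals $R_k\searrow R$, and choose $\alpha\in I$ with $r(\alpha)>R$.

**The form of $\theta$.** Let $x_0$ be a convergent of $\alpha$ with large denominator $N_0$. Choose $N_1=2^{n_1}\in[N_0^3,2N_0^3)$, and let $x_1$ be an odd multiple of $1/N_1$ in $[x_0+1/N_1,\,x_0+3/N_1]$. For $j\ge1$ we will set
$$x_{j+1}=x_j+2^{-n_{j+1}},\qquad n_{j+1}=3n_j+s_j2^{n_j},$$
where $s_j\ge0$ and $s_j2^{n_j}$ is an integer.

Lemma 7 applies for every choice of the $s_j$. Write $\ell_j=\ell(x_j)$ and $E_j=C_12^{-n_j/6}$. For a sufficiently large absolute integer $C_1$,
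$$|\ell_{j+1}-\ell_j+s_j|\le E_j-E_{j+1}\qquad(j\ge1).\tag{14}$$

By Lemma 7 and (13), $\ell_1-E_1\to\log_2r(\alpha)$ as $N_0\to\infty$. Fix $x_0$ so that
$$\ell_1-E_1>\log_2R,\qquad[x_1,x_1+2^{-n_1}]\subset I.$$
The finitely many digits of $x_1$ are built into the machine.

**Choosing the $s_j$.** We proceed in rounds, the first beginning at index $1$. Suppose round $k$ begins at index $j$. Put
$$\Delta=\max(0,\ \ell_j-E_j-\log_2R_k).$$
Start a computation of a number $s\in2^{-n_j}\mathbb Z$ with
$$\max(0,\ \Delta-2^{1-n_j})\le s\le\Delta.$$
This requires only an approximation of $\Delta$, so the computation terminates.

At each index $i=j,j+1,\dots$, run it for $n_i$ further steps. If it has not finished, set $s_i=0$. If it has finished, set $s_i=s$ and begin the next round at $j'=i+1$.

**The radius.** Summing (14) over round $k$ gives
$$\ell_{j'}-E_{j'}\ge\ell_j-E_j-s\ge\min(\ell_j-E_j,\ \log_2R_k)$$
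and
$$\ell_{j'}\le\ell_j+E_j-s\le\log_2R_k+2E_j+2^{1-n_j}.$$
By induction, the first inequality gives $\ell_{j'}-E_{j'}\ge\log_2R$ after every round. With the second, it gives $\ell_{j'}\to\log_2R$ as $k\to\infty$, also when $R=0$. By (13), the irrational $\theta=\lim x_j\in I$ satisfies $r(\theta)=R$.

**The running time.** Beyond position $n_1$, the binary expansion of $\theta$ has ones exactly at $n_2,n_3,\dots$.

After printing digit $n_i$, the machine spends $O(n_i)$ steps initializing the background computation if necessary, and advancing it. It then writes $n_{i+1}-n_i$ in binary. This also takes $O(n_i)$ steps, because any output of the background computation has length $O(n_i)$, and only a shift and an addition are needed.

The machine then counts this number down, printing zeros and finally a one. The first $h$ decrements of a binary counter of length $l$ take $O(h+l)$ steps in total. Since $n_{i+1}\ge3n_i$, the first $n$ digits are printed in time
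$$O\Big(n+\sum_{n_i\le n}n_i\Big)=O(n).$$
This proves 3.

**Non-computable Julia sets.** Let $\mathcal H\subset\{1,2,\dots\}$ be the halting set, and put
$$R=2^{-M}\Big(1-\sum_{k\in\mathcal H}4^{-k}\Big).$$
This number is right-computable but not computable. Every interval $I$ contains Brjuno numbers, so $R<\sup_Ir$ for large $M$. We obtain a linear-time $\theta\in I$ with $r(\theta)=R$. An oracle for a computable number adds no computational power, so $J(P_\theta)$ is not computable by (F4). ∎

With $\lambda=e^{2\pi i\theta}$, translation by $\lambda/2$ conjugates $P_\theta$ to $z^2+c$, where $c=\lambda/2-\lambda^2/4$. Hence polynomial-time parameters $c$ with non-computable Julia sets are dense in the boundary of the main cardioid.
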